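\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cut}{Cut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\I}{\mathcal I}
\newcommand{\E}{\mathbb E}
\allowdisplaybreaks[2]

\title[Optimal transportation on manifolds under A3w]{Smoothness of optimal transportation\\ on Riemannian manifolds under the A3w condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that on a closed Riemannian manifold satisfying A3w, the optimal map between positive Lipschitz densities stays uniformly away from the cut locus. There is no restriction on the dimension or on conjugate points. As a consequence, optimal maps between smooth positive densities are always smooth if and only if A3w holds.
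\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a closed connected smooth Riemannian manifold of dimension $n\ge2$. Let $f$ and $g$ be probability densities on $M$ such that, for some $0<\lambda<1$,
\begin{equation}\label{density}
\lambda\le f\le\lambda^{-1},\qquad \lambda\le g\le\lambda^{-1}.
\end{equation}
We consider optimal transportation from $f$ to $g$ with the cost $c(x,y)=d(x,y)^2/2$. McCann~\cite{McCann} showed that there is a unique optimal map and that it has the form $T(x)=\exp_xDu(x)$ for a $c$-convex potential $u$. We write $v$ for the dual potential.

Let $I(x)$ be the set of $p\in T_xM$ for which $t\mapsto\exp_x(tp)$ minimizes beyond $t=1$. The cut locus of $x$ is $\Cut(x)=\exp_x\partial I(x)$. For $p\in I(x)$, put
\[
H(x,p)=(D^2_xc)(x,\exp_xp),\qquad J(x,p)=|\det d_p\exp_x|.
\]
As long as $Du(x)\in I(x)$, a smooth potential solves
\begin{equation}\label{ma}
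\det[D^2u+H(x,Du)]=\frac{f(x)}{J(x,Du)\,g(T(x))}.
\end{equation}
The structural condition for this equation is the weak form of the condition of Ma, Trudinger and Wang~\cite{MTW,TW}.
\begin{itemize}
\item[\textup{(A3w)}] For $x\in M$, $p\in I(x)$ and $\xi,\eta\in T_xM$ with $\xi\cdot\eta=0$,
\[
D^2_{p_kp_l}H_{ij}(x,p)\,\xi_i\xi_j\eta_k\eta_l\le0.
\]
\end{itemize}

For smooth costs on Euclidean domains, the theory under \textup{(A3w)} is well developed. Interior regularity is due to Figalli, Kim and McCann~\cite{FKM} and to Liu, Trudinger and Wang~\cite{LTW}. Global regularity was obtained by Trudinger and Wang~\cite{TW} and, on general mutually $c$-convex domains, by Li, Wang and Wang~\cite{LWW}. Loeper~\cite{Loeper} showed that without \textup{(A3w)} there are smooth positive densities with a discontinuous optimal map. In that case one still has partial regularity~\cite{DPF}.

On a closed manifold, the cost is singular on the cut locus. The local theory applies only if the optimal map avoids this set, which is known as the stay-away property; see the survey~\cite{DPFsurvey}. Smoothness has been proved on flat tori by Cordero-Erausquin~\cite{CE}, on the round sphere by Loeper~\cite{LoeperSphere} using an estimate of Delano\"e and Loeper~\cite{DL}, and on products of spheres by Figalli, Kim and McCann~\cite{FKMspheres}. Loeper and Villani~\cite{LV} treated manifolds that satisfy the strict condition and have no conjugate cut points. Delano\"e and Ge~\cite{DG} treated nearly spherical manifolds, with a closeness assumption that depends on the densities.

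Continuity is better understood. Figalli, Rifford and Villani~\cite{FRV} related it to \textup{(A3w)} and the convexity of $I(x)$, and Figalli, Gallou\"et and Rifford~\cite{FGR} derived this convexity from \textup{(A3w)} on nonfocal manifolds. Two recent preprints of OpenAI~\cite{OA1,OA2} prove in general that \textup{(A3w)} implies the convexity of $I(x)$ and the H\"older continuity of $T$ and $T^{-1}$. They allow the graph of $T$ to meet conjugate cut points, and so leave smoothness open.

In this paper we prove the stay-away property under \textup{(A3w)} alone.

\begin{theorem}\label{stay}
Assume \textup{(A3w)} and~\eqref{density}, and let $f$ and $g$ be Lipschitz. Then $u,v\in C^1(M)$ and
\[
\dist\bigl(T(x),\Cut(x)\bigr)\ge C^{-1}\qquad(x\in M),
\]
where $C$ depends only on $M$, $\lambda$ and the Lipschitz constants of $f$ and $g$.
\end{theorem}

\begin{theorem}\label{smooth}
In the setting of Theorem~\ref{stay}, $u,v\in C^{2,\beta}(M)$ for every $0<\beta<1$. If $f,g\in C^{k,\beta}(M)$ with $k\ge1$, then $u,v\in C^{k+2,\beta}(M)$ and $T$ is a $C^{k+1,\beta}$ diffeomorphism.
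\end{theorem}

Together with Loeper's counterexample~\cite{Loeper}, see also~\cite[Chapter~12]{Villani}, this characterizes the manifolds on which optimal transportation is smooth.

\begin{corollary}\label{iff}
A closed connected Riemannian manifold of dimension $n\ge2$ satisfies \textup{(A3w)} if and only if the optimal map between any two smooth positive probability densities is a smooth diffeomorphism.
\end{corollary}

The theorems apply, for instance, to all metrics on $\mathbb S^n$ that are $C^4$ close to the round one, since these satisfy \textup{(A3w)} by~\cite{FRVsphere}. We do not know whether the Lipschitz assumption can be weakened to H\"older continuity.

The difficulty is that both $H$ and the right hand side of~\eqref{ma} blow up at a conjugate point. The conjugacy may have any multiplicity and may be arbitrarily degenerate, and \textup{(A3w)} provides no strict inequality. We do not analyze these singularities. We study instead the distance $\delta$ from $(x,Du(x))$ to the tangent cut locus in $TM$.

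The convexity of $I(x)$ and $I(y)$ makes $\delta$ almost concave in each of the two endpoint velocities. This is a real analogue of Oka's lemma on pseudoconvex domains. It does not control the mixed derivatives, and for these we apply \textup{(A3w)} to shortened geodesics. For the linearized operator $L$ we obtain
\[
L\delta\le C\Bigl(1+\delta\Lambda+\frac{|\nabla\delta|^2}{\delta}+\frac1{\delta S[e]}+\frac1{\delta S^*[e^*]}\Bigr).
\]
Here $\Lambda$ is essentially $\Delta u+\Delta v$, and $S[e]$ is essentially the second derivative of $u$ in the one direction that the shortening argument misses.

We then show that, for $\varphi$ supported where $\delta\le2\eps$, the error terms are controlled by the energy $\int|\nabla\varphi|^2$ with a gain of a positive power of $\eps$. For the first two terms this follows from the H\"older estimate, because the set $\{\delta\le2\eps\}$ has small density. For the last two we prove a Caccioppoli inequality for a weighted average of $c$-supports. In it we use a device from~\cite[Section~3]{OA2}: the identity $H(x,p)p=p$ allows one to test \textup{(A3w)} on vectors that are not orthogonal. Testing with negative powers of $\delta$, as in Moser~\cite{Moser}, then bounds $\delta$ from below.

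\section{Preliminaries}\label{prelim}

We work under the hypotheses of Theorem~\ref{stay}. The letter $C$ denotes constants with the dependence stated there. We identify $TM$ with $T^*M$, and compute in the cotangent charts $(x,p)$ over normal coordinates. Derivatives in these charts are written $\partial$, and covariant derivatives on $M$ are written $D$. For a quadratic form $A$ we put $A[\xi]=A(\xi,\xi)$.

A potential is a function $\max_y\{-c(\cdot,y)-\phi(y)\}$ with $\phi$ continuous. The functions $-c(\cdot,z)$ are potentials. The cost is uniformly Lipschitz and semiconcave in each variable. We normalize $u$ to have mean zero, and recall that
\[
\psi(x,y)=u(x)+v(y)+c(x,y)\ge0,\qquad \psi(x,T(x))=0.
\]
We use the following three results. Part (i) is \cite[Theorems 1.1 and 1.2(ii)]{OA1}, part (ii) is \cite[Theorem 1.1]{OA2}, and part (iii) is the interior theory of \cite[Theorem 1.2 and Remark 4.1]{LTW}, used as in~\cite{FKMspheres}.

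\begin{proposition}\label{input}
\textup{(i)} The set $I(x)$ is convex. For every potential $\phi$, the function $p\mapsto\frac12|p|^2+\phi(\exp_xp)$ has convex sublevel sets in $\overline{I(x)}$.

\textup{(ii)} The map $T$ is a homeomorphism. Both $T$ and $T^{-1}$ are H\"older continuous, with exponent and constant depending only on $M$ and $\lambda$.

\textup{(iii)} Suppose that $u\in C^1$ is strictly $c$-convex and $T(x)\notin\Cut(x)$. If $f,g\in C^{k,\beta}$ with $k\ge0$ and $0<\beta<1$, then $u\in C^{k+2,\beta}$ near $x$.
\end{proposition}

Let $\I=\{(x,p)\mid p\in I(x)\}$. For $X=(x,p)\in TM$, let $y=\exp_xp$, and let $q\in T_yM$ be the initial velocity of the reversed geodesic. The involution $X\mapsto X^*=(y,q)$ is smooth and preserves $\I$. A star will denote the corresponding object for the dual problem.

For $X$ near $\overline\I$ and small $\zeta$, define
\[
\begin{gathered}
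F(x,y,m)=2c(x,m)+2c(m,y),\qquad m_\zeta=\exp_x\tfrac12(p+\zeta),\\
N(X,\zeta)=F(x,y,m_\zeta)-\tfrac12|p|^2,\qquad G(X)=N_{\zeta\zeta}(X,0).
\end{gathered}
\]
The two halves of a minimizing geodesic are uniformly far from the cut locus. Hence $N$ and $G$ are smooth on a fixed neighborhood of $\overline\I\times\{0\}$, and $F_{xm}$, $F_{ym}$ have bounded inverses. Both $N$ and $N_\zeta$ vanish at $\zeta=0$. Put $E=d_p\exp_x$. Eliminating $m$ from $c=\min_mF$, we obtain on $\I$
\begin{equation}\label{schur}
G>0,\qquad H=F_{xx}-G^{-1},\qquad E=F_{my}^{-1}F_{mx}G,
\end{equation}
where the derivatives of $F$ are taken at the midpoint $m_0$. In particular, $J/\det G$ is smooth and positive, and $\ker G=\ker E$ on $\overline\I$.

For $p\in\overline{I(x)}$ and $0<\sigma\le1/2$, let $H_\sigma(p)=H(x,(1-\sigma)p)/(1-\sigma)$. Then $H_\sigma(p)[\xi]$ is the minimum of the index form on $[0,1-\sigma]$ among fields with end values $\xi$ and $0$. Thus $H_\sigma\le C$, and $H\le H_\sigma$ on $\I$. For $\sigma\le1/4$ we also have
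\begin{equation}\label{index}
H_\sigma(p)[\xi]\le H_{2\sigma}(p)[\xi+z]+C|z|^2/\sigma.
\end{equation}
To see this, take the minimizing field for $H_{2\sigma}(p)[\xi+z]$ and subtract the Jacobi field with initial value $z$ and zero initial derivative. These two fields are orthogonal for the index form. Extend the difference linearly to zero on $[1-2\sigma,1-\sigma]$. Taking $\xi=0$ in \eqref{index} gives
\begin{equation}\label{radial}
H_\sigma(p)\ge-C/\sigma,\qquad G(x,(1-\sigma)p)\ge\sigma/C.
\end{equation}

\emph{From now until the end of Proposition~\ref{apriori}, we assume that $f,g,u,v$ are smooth and that $\Gamma=\{(x,Du(x))\}$ is contained in $\I$.} No constant depends on this assumption.

\begin{lemma}\label{holder}
There is $\alpha\in(0,1/2)$ such that $\|u\|_{C^{1,\alpha}}+\|v\|_{C^{1,\alpha}}\le C$. If $\bar p\in\overline{I(x)}$ and $\psi(x,\exp_x\bar p)\le h\le1$, then $|\bar p-Du(x)|\le Ch^{\alpha/2}$.
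\end{lemma}

\begin{proof}
By Proposition~\ref{input}(ii), $|Du(x)|=d(x,T(x))$ is H\"older continuous with some exponent $4\alpha\le1$. In a chart, let $p_i=Du(x_i)$, $r=|x_1-x_2|$ and $p_0=(p_1+p_2)/2$. By semiconvexity,
\[
u(x)\ge u(x_1)+p_0\cdot(x-x_1)-Cr-C|x-x_1|^2.
\]
Minimizing $u(x)-p_0\cdot x+2C|x-x_1|^2$ gives a point $x_3$ with $|x_3-x_1|+|Du(x_3)-p_0|\le C\sqrt r$. Hence $|p_0|^2$, $|p_1|^2$ and $|p_2|^2$ agree up to $Cr^{2\alpha}$. The parallelogram law gives $|p_1-p_2|\le Cr^\alpha$. The same argument applies to $v$.

For the last assertion, semiconcavity of $c$ gives $u(x+z)\ge u(x)-h+\bar p\cdot z-C|z|^2$. Take $z$ in the direction of $\bar p-Du(x)$, with length comparable to $\sqrt h$.
\end{proof}

On $\Gamma$, set
\[
w=D^2u+H>0,\qquad S=D^2u+F_{xx}=w+G^{-1}\ge C^{-1},\qquad \Lambda=\tr S+\tr S^*.
\]
We regard functions on $\Gamma$ as functions of $x$ or of $y$, and let $\mu=f\dd x=g\dd y$. Since $\tr S\le\Delta u+C$, we have $\int\Lambda\dd\mu\le C$.

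A tangent vector to $\Gamma$ satisfies $\dot y=Ew\dot x$. The formula $w[\dot x]=-c_{xy}(\dot x,\dot y)=w^*[\dot y]$ defines a metric on $\Gamma$, as in~\cite{KMW}. The symbols $\nabla\phi$, $|\nabla\phi|$ and $\langle\cdot,\cdot\rangle$ refer to this metric. Define $L\phi=\dv_\mu\nabla\phi$. The field $\nabla\phi$ has $\dot y=E\,D\phi$, which is the velocity of $T$ under the variation $u+\tau\phi$. Computing its divergence in the variable $y$ gives
\begin{equation}\label{linear}
L\phi=w^{-1}:\bigl(D^2\phi+\partial_{D\phi}H\bigr)+\partial_{D\phi}\log\bigl(J\cdot g\circ\exp_x\bigr),
\end{equation}
where $\partial_\zeta$ denotes differentiation in $p$ in the direction $\zeta$.

The next lemma gives a formula for $L$ with no singular coefficient.

\begin{lemma}\label{split}
Let $\{V_j\}$ and $\{V_j^*\}$ be bases of $T_X\Gamma$ that are orthonormal for $S[\dot x]$ and $S^*[\dot y]$, respectively. Then $\sum V_j\otimes V_j+\sum V^*_j\otimes V^*_j$ is the inverse of the metric, and
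\begin{equation}\label{traces}
\sum_j\bigl(|V_j|^2+|V_j^*|^2\bigr)+w^{-1}:G^{-2}+\tr G^{-1}+\tr w\le C\Lambda.
\end{equation}
For every smooth function $\Phi$ on $TM$,
\begin{equation}\label{formula}
L\Phi=\sum_j\partial^2\Phi[V_j]+\sum_j\partial_*^2\Phi[V_j^*]+O(|d\Phi|),
\end{equation}
where $\partial^2$ and $\partial^2_*$ are the Hessians in the charts $(x,p)$ and $(y,q)$.
\end{lemma}

\begin{proof}
Let $m$ be the midpoint. Differentiating $F_m=0$ and $Du+F_x=0$ along $\Gamma$ gives
\[
F_{mx}\dot x+F_{my}\dot y+F_{mm}\dot m=0,\qquad S\dot x=-F_{xm}\dot m.
\]
Thus $\dot m$ is a linear coordinate on $T_X\Gamma$. Put $P=F_{mx}S^{-1}F_{xm}$ and $Q=F_{my}(S^*)^{-1}F_{ym}$. Then
\[
\begin{gathered}
F_{mx}\dot x=-P\dot m,\qquad F_{my}\dot y=-Q\dot m,\qquad P+Q=F_{mm},\\
S[\dot x]=P[\dot m],\qquad S^*[\dot y]=Q[\dot m],\qquad w[\dot x]=\bigl(P(P+Q)^{-1}Q\bigr)[\dot m].
\end{gathered}
\]
The inverse of the last form is $P^{-1}+Q^{-1}$, which proves the first assertion. The estimate \eqref{traces} follows from $|V|\le C|\dot m|$, $\tr(P^{-1}+Q^{-1})\le C\Lambda$ and $G^{-1}\dot x=S\dot x-w\dot x$.

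In the coordinates $(x,y)$ on $\I$ we have $\Phi_p\cdot w\dot x=\Phi_y\cdot\dot y$, and dually. Hence $\nabla\Phi$ is the sum of the tangent field with $\dot x=\Phi_p$ and the tangent field with $\dot y=\Phi_q$. Therefore
\[
L\Phi=\dv_x\Phi_p+\dv_y\Phi_q+O(|d\Phi|).
\]
This uses the Lipschitz bounds for $f$ and $g$. Write $\xi_j$ and $\dot m_j$ for the components of $V_j$. Since $\{S\xi_j\}$ is the basis dual to $\{\xi_j\}$,
\[
\dv_x\Phi_p=\sum_j\partial^2\Phi\bigl(V_j,(0,S\xi_j)\bigr).
\]
Let $U(\omega)\in T_X(TM)$ be the vector with $\dot m=0$ and $-F_{mx}\dot x=F_{my}\dot y=\omega$. Then $V_j-(0,S\xi_j)=U(P\dot m_j)$. As $\{P\dot m_j\}$ is dual to $\{\dot m_j\}$, the tensor $\mathsf T=\sum V_j\otimes U(P\dot m_j)$ is the contraction of the bounded maps $\dot m\mapsto V$ and $U$. On the dual side the same computation gives $-\sum V_j^*\otimes U(Q\dot m_j^*)=-\mathsf T$. The two error terms therefore add up to $(\partial^2_*\Phi-\partial^2\Phi):\mathsf T=O(|d\Phi|)$.
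\end{proof}

\section{The distance to the cut locus}\label{distance}

Fix a proper smooth embedding $\iota$ of $TM$ in a Euclidean space, and define
\[
\delta(X)=\dist\bigl(\iota X,\iota(TM\setminus\I)\bigr).
\]
This function is Lipschitz, and it is locally semiconcave in $\I$. For small $\rho\ge0$ and $|\theta|\le2$, put
\[
N_\rho(X,\theta)=\rho^{-2}N(X,\rho\theta),\qquad N_0(X,\theta)=\tfrac12G(X)[\theta].
\]
These functions are smooth in $(\rho,X,\theta)$. They are nonnegative for $X\in\overline\I$, and positive for $X\in\I$ and $\theta\neq0$.

\begin{lemma}\label{barrier}
There is $r_0\ge C^{-1}$ with the following property. Let $\hat X=(\hat x,\hat p)\in\partial\I$ be within distance $r\le r_0$ of $\Gamma$. Then there are a unit vector $e$ and $0\le\rho\le Cr^{\alpha/2}$ such that either $\rho>0$ and $\hat p+\rho e$ is a second minimizing velocity to $\exp_{\hat x}\hat p$, or $\rho=0$ and $G(\hat X)e=0$. In both cases $N_\rho(\hat X,e)=0$, and
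\begin{equation}\label{transversal}
\hat p\cdot\partial_pN_\rho(\hat X,e)\le-C^{-1},\qquad |\hat p\cdot e|\le\rho/2,\qquad G(\hat X)[e]\le C\rho^2.
\end{equation}
\end{lemma}

\begin{proof}
A cut point is either conjugate or reached by a second minimizing geodesic. Since $\psi(\hat x,\exp_{\hat x}\hat p)\le Cr$, the bound for $\rho$ follows from Lemma~\ref{holder}.

If $\rho=0$, the first inequality follows from \eqref{radial} and the second from the Gauss lemma. If $\rho>0$, the second follows from $|\hat p+\rho e|=|\hat p|$. Let $q,q'$ be the two reversed velocities. Since $N_\zeta(\hat X,\rho e)=0$, the first variation formula gives
\[
\hat p\cdot\partial_pN(\hat X,\rho e)=q'\cdot q-|q|^2=-\tfrac12|q'-q|^2\le-\rho^2/C.
\]
Finally, $\tau\mapsto N_\tau(\hat X,e)$ is smooth and nonnegative for small $|\tau|$, and vanishes at $\tau=\rho$. Its value at $0$ is therefore at most $C\rho^2$.
\end{proof}

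Decreasing $r_0$ if necessary, we see from \eqref{transversal} that $e$ and $\partial_pN_\rho(\hat X,e)$ are uniformly linearly independent.

The convexity of $I(\hat x)$ suggests that $N_\rho$ can be made concave in $p$ by moving $\theta$. The next lemma shows that, for directions orthogonal to $e$, this can be done with control on the velocity of $\theta$.

\begin{lemma}\label{selection}
There is $s_0\ge C^{-1}$ such that the following holds in the setting of Lemma~\ref{barrier}. If $\eta\cdot e=\eta\cdot\partial_pN_\rho(\hat X,e)=0$ and $0<s\le s_0$, there is a vector $W$ such that the Hessian of $N_\rho$ in $(X,\theta)$ satisfies
\begin{equation}\label{select}
\partial^2N_\rho(\hat X,e)\bigl[((0,\eta),W)\bigr]+\frac s8|W|^2\le Cs|\eta|^2.
\end{equation}
\end{lemma}

\begin{proof}
Let $\gamma(t)=\exp_{\hat x}(t\hat p)$. Suppose first that $\rho>0$, and set
\begin{equation}\label{zz}
z=\gamma(s),\qquad z'=\exp_{\hat x}\bigl(s(\hat p+\rho e)\bigr),\qquad a=\log_zz'=s\rho\,(e+O(s)).
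\end{equation}
For $\pi\in T_zM$ near $\pi_0=\dot\gamma(s)$, consider the geodesic through $z$ with velocity $\pi$ at time $s$. Let $X(\pi)$ be its initial data and $y(\pi)$ its position at time $1$. In the chart, $X(\pi)=(\hat x,\pi)+O(s)$ in $C^2$. By Proposition~\ref{input}(i), applied to $-c(z',\cdot)$, the function
\[
\chi(\pi)=\frac{c(z',y(\pi))-c(z,y(\pi))}{1-s}
\]
is quasiconcave near $\pi_0$. It is smooth there, because neither $z$ nor $z'$ is a cut point of $\gamma(1)$.

We break the geodesic from $z'$ to $y(\pi)$ at time $1/2$. With $X=X(\pi)=(x,p)$, this gives
\[
\chi(\pi)=\min_\zeta\bigl\{N(X,\zeta)+sR(X,\zeta)+b(m_\zeta)\bigr\},
\]
where
\[
sR(X,\zeta)=\frac{c(\exp_x(sp),m_\zeta)}{1/2-s}+\frac s2|p|^2-2c(x,m_\zeta),\qquad
b(m)=\frac{c(z',m)-c(z,m)}{1/2-s}.
\]
At $\pi_0$ the minimum is attained only at $\zeta=\rho e$.

The function $R$ is smooth up to $s=0$, where it equals $|\zeta|^2/2$. It is nonnegative and vanishes at $\zeta=0$. We also have $b=O(s\rho)$ in $C^3$, and $b(m_0)=-a\cdot\pi+O(s^2\rho^2)$ in $C^2$ as a function of $\pi$. Putting $\zeta=\rho\theta$, we obtain
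\begin{equation}\label{envelope}
\rho^{-2}\chi(\pi)=-\rho^{-2}a\cdot\pi+\min_\theta\bigl\{N_\rho(X(\pi),\theta)+s\widetilde R(\pi,\theta)\bigr\},
\end{equation}
with $\|\widetilde R\|_{C^2}\le C$ and $\widetilde R_{\theta\theta}\ge1/4$. Since $N_\rho(\hat X,\cdot)$ has a minimum at $e$, the minimum in \eqref{envelope} is nondegenerate.

At $(\pi_0,e)$, the $\pi$-gradient of the expression in braces is $\partial_pN_\rho+O(s)$. By uniform independence, there is $\eta'=\eta+O(s|\eta|)$ orthogonal both to this gradient and to $a$. Along the line $\pi_0+\tau\eta'$ we have $\chi'(0)=0$, and hence $\chi''(0)\le0$ by quasiconcavity. Let $W$ be the velocity of the minimizer in \eqref{envelope}. Since $\dot X=(0,\eta)+O(s|\eta|)$ and $\ddot X=O(s|\eta|^2)$,
\[
0\ge\rho^{-2}\chi''(0)\ge\partial^2N_\rho\bigl[((0,\eta),W)\bigr]-Cs|\eta|(|\eta|+|W|)+\frac s4|W|^2.
\]
This proves \eqref{select}.

Now let $\rho=0$. For fixed $s$ and small $\rho'>0$, follow the geodesic from $\gamma(1)$ through $m_{\rho'e}$ back to time $s$, and call the resulting point $z'$. It is not a cut point of $\gamma(1)$. The Jacobi field with initial data $(0,e)$ vanishes at time $1$. Hence $a/\rho'$ converges to the value of this field at time $s$ as $\rho'\to0$, and $a=s\rho'(e+O(s))$ as in \eqref{zz}. Moreover, $N_{\rho'}\to N_0$ in $C^2$. For $\rho'$ small enough, the difference can be absorbed in $s\widetilde R$, and the same argument applies.
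\end{proof}

For each $X\in\Gamma$ with $\delta(X)\le r_0$, fix a nearest point $\hat X\in\partial\I$ and a pair $(\rho,e)$ from Lemma~\ref{barrier}. Fix also a pair $(\rho^*,e^*)$ for $\hat X^*$. We make these choices measurably. Put $\Phi(X')=|\iota X'-\iota\hat X|$.

\begin{lemma}\label{support}
For each $V=(\xi,\eta)\in T_X(TM)$, there is a smooth function $\Phi_V\ge\delta$ near $X$ that agrees with $\Phi$ to first order at $X$ and satisfies
\begin{equation}\label{oka}
\partial^2\Phi_V[V]\le C\Bigl(\delta|V|^2+\frac{|d\Phi(V)|^2}{\delta}+\frac{|\xi|^2}{\delta}\Bigr).
\end{equation}
If $(\eta+F_{xx}\xi)\cdot e=0$, the last term can be replaced by $|\xi||V|$.
\end{lemma}

\begin{proof}
Assume $V\ne0$. Let $Y(\tau)$ be a smooth curve outside $\I$ with $Y(0)=\hat X$ and $\dot Y(0)=V'$. Choose a linear form $l$ with $l(V)=1$, and set
\[
\Phi_V(X')=\bigl|\iota X'-\iota Y(l(X'-X))\bigr|.
\]
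Then $\Phi_V\ge\delta$. Since $\hat X$ is a nearest point, $d\Phi_V=d\Phi$ at $X$. Differentiating twice gives
\begin{equation}\label{second}
\partial^2\Phi_V[V]\le C\bigl(\delta^{-1}|V-V'|^2+\delta|V|^2+|\ddot Y(0)|\bigr).
\end{equation}

Let $dN_\rho$ denote the differential in $X$ at $(\hat X,e)$. The set $\{N_\rho(\cdot,e)\le0\}$ lies outside $\I$, so $\hat X$ is also a nearest point of this set. Hence $dN_\rho$ is a bounded multiple of $d\Phi$, up to $O(\delta)$, and
\[
|dN_\rho(V)|\le C(|d\Phi(V)|+\delta|V|).
\]
Put $\kappa=|\xi|+|d\Phi(V)|+\delta|V|$. By \eqref{transversal}, there is a vertical vector $V'$ with $dN_\rho(V')=0$ and $|V-V'|\le C\kappa$. The convex set $I(\hat x)$ lies in $\{N_\rho(\cdot,e)>0\}$, so the tangent hyperplane of this level set at $\hat p$ supports it. Thus $Y(\tau)=\hat X+\tau V'$ lies outside $\I$, and \eqref{second} gives \eqref{oka}.

Suppose now that $(\eta+F_{xx}\xi)\cdot e=0$. Let $V'=V-\kappa'(0,\hat p)$, where $\kappa'$ is chosen so that $dN_\rho(V')=0$. Then $|\kappa'|\le C(|d\Phi(V)|+\delta|V|)$. By uniform independence, there is $\eta_0$ as in Lemma~\ref{selection} with $|V'-(0,\eta_0)|\le C\kappa$. Apply that lemma with $s=\max\{\delta,s_0|\xi|/|V|\}$; we may assume $r_0\le s_0$. We obtain
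\[
\begin{aligned}
\partial^2N_\rho[(V',W)]
&\le Cs|V|^2-\frac s8|W|^2+C\kappa(|V|+|W|)\\
&\le Cs|V|^2+C\kappa^2/s\\
&\le C\bigl(\delta|V|^2+\delta^{-1}|d\Phi(V)|^2+|\xi||V|\bigr)=:B.
\end{aligned}
\]
Take $Y(\tau)=\hat X+\tau V'+C'B\tau^2(0,\hat p)$ with $C'$ large. Since $\partial_\theta N_\rho(\hat X,e)=0$, \eqref{transversal} gives $N_\rho(Y(\tau),e+\tau W)\le0$ for small $\tau$. Thus $Y$ lies outside $\I$, and \eqref{second} completes the proof.
\end{proof}

\begin{proposition}\label{super}
Almost everywhere on $\Gamma\cap\{\delta\le r_0\}$,
\begin{equation}\label{inequality}
L\delta\le C\Bigl(1+\delta\Lambda+\frac{|\nabla\delta|^2}{\delta}+\frac1{\delta S[e]}+\frac1{\delta S^*[e^*]}\Bigr).
\end{equation}
\end{proposition}

\begin{proof}
The restriction of $\delta$ to $\Gamma$ is semiconcave. Let $X$ be a point where it is twice differentiable. The function $\delta-\Phi$ on $\Gamma$ has a maximum at $X$, and its second derivative in a direction $V$ is at most $\partial^2(\Phi_V-\Phi)[V]$. Let $\Phi^*_V$ be the supports given by Lemma~\ref{support} for the dual problem. By Lemma~\ref{split},
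\[
L\delta=L\Phi+L(\delta-\Phi)\le C+\sum_j\partial^2\Phi_{V_j}[V_j]+\sum_j\partial^2_*\Phi^*_{V^*_j}[V_j^*].
\]
By symmetry, it suffices to estimate the first sum for one choice of basis.

Write $\xi_j$ for the $x$-component of $V_j$, and $\theta_j=S\xi_j$. Take $\xi_1=e/\sqrt{S[e]}$. Then $\theta_2,\dots,\theta_n$ are orthogonal to $e$, and we may choose them mutually orthogonal. Since $\xi_j\cdot\theta_k=\delta_{jk}$,
\[
\xi_j=\frac{\theta_j}{|\theta_j|^2}+a_je,\qquad |a_j||\theta_j|\le\frac{|\theta_1|}{e\cdot\theta_1}\le\Bigl(\frac{\Lambda}{S[e]}\Bigr)^{1/2}\qquad(j\ge2).
\]
As $|V_j|\le C|\theta_j|$, it follows that
\[
|\xi_j||V_j|\le C\Bigl(1+\delta\Lambda+\frac1{\delta S[e]}\Bigr)\qquad(j\ge2).
\]
Apply \eqref{oka} to $V_1$, and the second assertion of Lemma~\ref{support} to $V_2,\dots,V_n$. Since $\sum|V_j|^2\le C\Lambda$ and $\sum|d\Phi(V_j)|^2\le|\nabla\delta|^2$, we obtain \eqref{inequality}.
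\end{proof}

\section{Integral estimates}\label{integral}

In this section, $0<\eps\le\eps_0$ with $\eps_0\ge C^{-1}$ sufficiently small, and $\varphi\ge0$ is a Lipschitz function on $\Gamma$ supported in $\{\delta\le2\eps\}$. By Lemma~\ref{barrier} and the smoothness of $N_\rho$, on this set we have
\begin{equation}\label{near}
\rho^2\le C\eps^\alpha,\qquad N(X,\rho e)\le C\eps\rho^2,\qquad S[e]\ge\frac1{G(X)[e]}\ge\frac{C^{-1}}{\eps+\rho^2}.
\end{equation}

\begin{proposition}\label{poincare}
We have
\[
\int\varphi^2\bigl(\eps^{-1}+\Lambda\bigr)\dd\mu\le C\eps^{2\alpha}\int|\nabla\varphi|^2\dd\mu.
\]
\end{proposition}

\begin{proof}
Let $r=A\eps^{1/(1-\alpha)}$, with $A$ a large constant. We first show that $\{\delta\le2\eps\}$ fills at most half of any ball $B_r\subset M$. Work in a chart, and let $\bar u=u+C|x|^2$ be convex.

Suppose that $\delta\le2\eps$ at $x$ and $\rho>0$. Since $u\ge-F(\cdot,y,m_{\rho e})-v(y)$, \eqref{near} gives
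\[
u(x+z)\ge u(x)+(p+\rho e)\cdot z-C\eps\rho^2-C|z|^2.
\]
Taking for $z$ a large multiple of $\eps\rho e$, we get
\[
\bar u(x+z)-\bar u(x)-D\bar u(x)\cdot z\ge C^{-1}|z|^2/\eps.
\]
By Lemma~\ref{holder}, $2|z|\le r$ if $A$ is large. As a function of $z$, the left hand side is nonnegative and convex. Its mean on the sphere of radius $2|z|$ is therefore at least $C^{-1}|z|^2/\eps$. Hence the mean of $\Delta\bar u$ is at least $(C\eps)^{-1}$ on some ball centered at $x$ of radius at most $r$. If $\rho=0$, the same conclusion follows from the last inequality in \eqref{near}. By Vitali's lemma and Lemma~\ref{holder},
\[
|\{\delta\le2\eps\}\cap B_r|\le C\eps\int_{B_{2r}}\Delta\bar u\le C\eps r^{n-1+\alpha}=CA^{\alpha-1}r^n.
\]
This proves the claim for large $A$.

The $L^1$ Poincar\'e inequality, applied to $\varphi^2$ on a covering by such balls, now gives
\[
\int\varphi^2\dd x\le Cr\int\varphi|D\varphi|\dd x.
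\]
Mollifying $Du$ at scale $r$, we obtain a vector field $U$ with $|U-Du|\le Cr^\alpha$ and $|\dv U|\le Cr^{\alpha-1}$. Since $\tr S\le\Delta u+C$, integration by parts yields
\[
\int\varphi^2\tr S\dd x\le Cr^{\alpha-1}\int\varphi^2\dd x+Cr^\alpha\int\varphi|D\varphi|\dd x\le Cr^\alpha\int\varphi|D\varphi|\dd x.
\]
Use $|D\varphi|^2\le\tr S\,|\nabla\varphi|^2$ and the Cauchy--Schwarz inequality. We find
\[
\int\varphi^2\tr S\dd\mu\le Cr^{2\alpha}\int|\nabla\varphi|^2\dd\mu,\qquad
\int\varphi^2\dd\mu\le Cr^{1+\alpha}\int|\nabla\varphi|^2\dd\mu.
\]
The same bound holds for $\tr S^*$. Since $r^{1+\alpha}\le C\eps r^{2\alpha}$ and $r\le C\eps$, the result follows.
\end{proof}

To estimate $1/S[e]$, we need an upper bound for $L$ applied to the difference between $u$ and a $c$-support. A good bound is available when the geodesic to the focus of the support is the shorter one.

\begin{lemma}\label{inward}
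Let $(x,p)\in\Gamma$, $0<s\le1/8$ and $\tilde p=(1-s)p$. Let $\bar p=\tilde p+\zeta\in I(x)$ and $\phi=(1-s)u+c(\cdot,\exp_x\bar p)$. Then $L\phi\le C\Lambda$ at $x$. If $\zeta\ne0$ and $|\bar p|\le|\tilde p|$, then at $x$
\begin{equation}\label{Lphi}
L\phi\le C\Bigl(1+\sigma\Lambda+\frac{|\nabla\phi|^2}{\sigma|\tilde p\cdot\zeta|}\Bigr)\qquad(s\le\sigma\le1/4).
\end{equation}
\end{lemma}

\begin{proof}
We omit $x$ from the notation. Since $D\phi=-\zeta$, \eqref{linear} gives
\begin{equation}\label{Lphi0}
L\phi\le C+Cs\Lambda+w^{-1}:\bigl(H(\bar p)-H(p)-\partial_\zeta H(p)\bigr)-\partial_\zeta\log\det G(p).
\end{equation}
The bound $L\phi\le C\Lambda$ follows from \eqref{schur} and \eqref{traces}.

Now assume $|\bar p|\le|\tilde p|$, so that $|\tilde p\cdot\zeta|\ge|\zeta|^2/2$. We claim that for every $\xi$, with $\eta=G(p)^{-1}\xi$,
\begin{equation}\label{defect}
\bigl(H_\sigma(\bar p)-H(p)-\partial_\zeta H(p)\bigr)[\xi]\le C\sigma|\eta|^2+\frac{C(\xi\cdot\zeta)^2}{\sigma|\tilde p\cdot\zeta|}.
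\end{equation}
Let $B=\operatorname{Id}-H$. Then $B(p)p=0$, and hence $\partial_\zeta B(p)\,p=-B(p)\zeta$. Put
\[
p_1=(1-2\sigma)\tilde p,\qquad \zeta_1=(1-2\sigma)\zeta,\qquad \xi_1=G(p_1)\eta=\xi+O(\sigma|\eta|).
\]
By \eqref{schur}, $(B+\partial_\zeta B)(p)[\xi]$ equals $(G-\partial_\zeta G)(p)[\eta]$ plus a form in $\xi$ with smooth coefficients. Therefore
\[
(B+\partial_\zeta B)(p)[\xi]=(B+\partial_{\zeta_1}B)(p_1)[\xi_1]+O(\sigma|\eta|^2).
\]
Let $\kappa=\xi_1\cdot\zeta/p_1\cdot\zeta$, so that $\xi_1-\kappa p_1$ is orthogonal to $\zeta$. The segment $[p_1,p_1+\zeta_1]$ lies in $I(x)$, and $B[\xi_1-\kappa p_1]$ is convex on it by \textup{(A3w)}. The tangent line inequality and the radial identities give
\[
(B+\partial_{\zeta_1}B)(p_1)[\xi_1]\le B((1-2\sigma)\bar p)[\xi_1+\kappa\zeta_1]-2\kappa B(p_1)(\zeta_1,\xi_1).
\]
Here $|B(p_1)\xi_1|\le C|\eta|$. With $z=\xi_1+\kappa\zeta_1-\xi$, we have
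\[
|\kappa\zeta|+|z|\le C\sigma|\eta|+C|\xi\cdot\zeta|\,|\tilde p\cdot\zeta|^{-1/2}.
\]
By \eqref{index} and $H_{2\sigma}\le C$,
\[
B((1-2\sigma)\bar p)[\xi+z]\le|\xi|^2-H_\sigma(\bar p)[\xi]+C\sigma|\xi|^2+C|z|^2/\sigma.
\]
These inequalities prove \eqref{defect}.

Next let $\eta$ be a unit eigenvector of $G(p)$ with eigenvalue $d\le1/8$. Apply \eqref{defect} with $\xi=d\eta$ and with $d+s$ in place of $\sigma$. By \eqref{radial}, we obtain $-\partial_\zeta G(p)[\eta]\le C(d+s)$. For larger eigenvalues this bound is trivial. Thus
\[
-\partial_\zeta\log\det G(p)\le C+Cs\tr G^{-1}\le C+Cs\Lambda.
\]
Finally, sum \eqref{defect} over a $w$-orthonormal basis. Using $H(\bar p)\le H_\sigma(\bar p)$ and \eqref{traces} in \eqref{Lphi0}, we obtain \eqref{Lphi}.
\end{proof}

\begin{proposition}\label{reciprocal}
We have
\[
\int_{\{\delta\le\eps\}}\frac{\varphi^2}{\eps^2S[e]}\dd\mu\le C\eps^{\alpha/2}\int|\nabla\varphi|^2\dd\mu.
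\]
The same estimate holds for $S^*[e^*]$.
\end{proposition}

\begin{proof}
Put $\ell=\log(1/\eps)$. The set where $\rho^2\le\eps\ell^3$ is covered by \eqref{near} and Proposition~\ref{poincare}. The rest is a union of at most $C\ell$ sets
\[
A_r=\{\delta\le\eps,\ r\le\rho<2r\},\qquad \eps\ell^3\le r^2\le C\eps^\alpha.
\]
Fix $r$ and let $h=\eps r^2$. By Proposition~\ref{poincare} again, it suffices to prove
\begin{equation}\label{goal}
\int_{A_r}\frac{\varphi^2}{\eps S[e]}\dd\mu\le\ell^C\int\bigl(\varphi^2(1+\eps\Lambda)+h|\nabla\varphi|^2\bigr)\dd\mu.
\end{equation}

\emph{Step 1. A segment in a small section.}
Let $s=C_1\eps$, where $C_1\ge1$ is chosen below. Define
\[
\tilde v(m)=\max_x\{-c(x,m)-(1-s)u(x)\},\qquad \tilde\psi(x,m)=(1-s)u(x)+\tilde v(m)+c(x,m).
\]
For $(x,p)\in\Gamma$ and $y=T(x)$, the inequality $c(\cdot,y)\le c(\cdot,m)/(1-s)+c(m,y)/s$ gives
\begin{equation}\label{tilde}
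0\le\tilde\psi(x,m)\le c(x,m)+(1-s)\bigl(c(m,y)/s-c(x,y)\bigr).
\end{equation}
We write $m=\exp_x\bar p$ with $\bar p\in\overline{I(x)}$, and put $\tilde p=(1-s)p$ and $\zeta=\bar p-\tilde p$. As a function of $\bar p$, $\tilde\psi$ has convex sublevel sets by Proposition~\ref{input}(i), and it vanishes at $\tilde p$ by \eqref{tilde}. The proof of Lemma~\ref{holder} gives $|\zeta|\le C\tilde\psi^{\alpha/2}$.

Let $X\in A_r$ and $p'=p+\rho e$. We claim that
\begin{equation}\label{chord}
[\tilde p,(1-s)p']\subset\overline{I(x)},\qquad \tilde\psi\le C_2h\quad\text{on this segment}.
\end{equation}
The point $(x,p')$ is within $C\eps$ of $X'=(\hat x,\hat p+\rho e)\in\partial\I$. Let $\tau p'\in\partial I(x)$ with $\tau>0$. By continuity of the cut time, $\tau$ is close to $1$. Lemma~\ref{barrier} then provides a function $N_{\rho_1}(\cdot,e_1)$ that vanishes at $(x,\tau p')$, decreases at a uniform rate along the ray, and is nonnegative at $X'$. Hence $\tau\ge1-C\eps$. We fix $C_1$ so that $(1-s)p'\in\overline{I(x)}$.

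Let $(y',q')=(x,p')^*$, and set
\[
a=\log_{y'}y,\qquad b=\tfrac12|p'|^2-\tfrac12|p|^2-q'\cdot a.
\]
These are smooth functions of $X$ and $p'-p$. Together with their $X$-derivatives, they are $O(|p'-p|)$ and $O(|p'-p|^2)$, respectively; for $b$ we use the Gauss lemma. Both vanish at $(\hat X,\rho e)$. Thus $|a|\le C\eps\rho$ and $|b|\le C\eps\rho^2$. For $m=\exp_x((1-s)p')$, semiconcavity gives
\[
c(m,y)/s\le\tfrac s2|p'|^2-q'\cdot a+C|a|^2/s.
\]
By \eqref{tilde}, $\tilde\psi(x,m)\le|b|+C|a|^2/s\le Ch$. Convexity of the sublevel sets proves \eqref{chord}.

\emph{Step 2. A weighted average of supports.}
Set $\nu=\ell^2$, $\omega=\ell^{-3}$ and $t_0=r^2/40$. For every $x,m\in M$, let
\[
t=\tilde v(m)-v(T(x)),\qquad K=(t_+/t_0)^\nu e^{-\tilde\psi/h},\qquad Z(x)=1+\int_MK\dd m.
\]
Write $\E\phi=Z^{-1}\int_M\phi K\dd m$. Then $\E1\le1$ and $1\le Z^\omega\le C$. With $t'=\frac12|\tilde p|^2-\frac12|\bar p|^2$, which is concave in $\bar p$, we have $t=t'+\tilde\psi+O(\eps)$. In particular,
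\begin{equation}\label{tt}
|t-t'|\le t_0/\nu\qquad\text{whenever }\tilde\psi\le2h\ell^4.
\end{equation}
Where $t\ge t_0/2$, $\log K$ varies by at most $C$ when $m$ moves by $h$. Hence
\begin{equation}\label{Zlower}
Z\ge C^{-1}h^nK\qquad\text{whenever }t\ge t_0/2.
\end{equation}

Let $\mathcal O(x)$ be the set of $m\notin\Cut(x)$ with
\[
t\ge t_0/2,\qquad \tilde\psi\le h\ell^4,\qquad |\zeta|^2\le100t.
\]
We claim that
\begin{equation}\label{negligible}
(1+t^{-1})K/Z\le\eps^{10}\qquad\text{for a.e. }m\notin\mathcal O(x)\text{ with }t>0.
\end{equation}
If the first condition fails, then $K/t\le2^{1-\nu}/t_0$. If the second fails, then $K\le e^{C\ell^3-\ell^4}$. If only the third fails, consider the midpoint of $[\tilde p,\bar p]$. There $\tilde\psi$ is no larger, while $t'$ is at least $|\zeta|^2/8$. So $K$ is at least $4^\nu$ times larger, and \eqref{Zlower} applies. This proves \eqref{negligible}.

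On $\mathcal O(x)$ we have $|\bar p|\le|\tilde p|$ and
\[
t/2\le-\tilde p\cdot\zeta=t'+\tfrac12|\zeta|^2\le60t.
\]
Apply Lemma~\ref{inward} with $\sigma=\eps\ell^4$ on $\mathcal O(x)$, and use $L\tilde\psi\le C\Lambda$ elsewhere. Since $C/(\sigma t_0)\le\omega/(4h)$, we obtain
\begin{equation}\label{EL}
\E L\tilde\psi\le C(1+\eps\ell^4\Lambda)+\frac\omega{4h}\E|\nabla\tilde\psi|^2.
\end{equation}

\emph{Step 3. The Caccioppoli inequality.}
For fixed $m$, the function $\tilde\psi(\cdot,m)$ is semiconcave. Testing with $\varphi^2Z^{\omega-1}K\ge0$ and integrating in $m$, we get
\[
-\iint\langle\nabla(\varphi^2Z^{\omega-1}K),\nabla\tilde\psi\rangle\dd m\dd\mu\le\int\varphi^2Z^\omega\,\E L\tilde\psi\dd\mu.
\]
We have $\nabla K=-K(\nabla\tilde\psi/h+\nu\nabla v/t)$. The field $\nabla\tilde\psi$ has $\dot y=-E\zeta$, so the Gauss lemma gives
\[
\langle\nabla v,\nabla\tilde\psi\rangle=-q\cdot E\zeta=p\cdot\zeta.
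\]
This expression does not involve $w$. The left hand side of the integral inequality therefore equals
\[
\int\varphi^2Z^\omega\mathcal B\dd\mu-2\int\varphi Z^\omega\langle\nabla\varphi,\E\nabla\tilde\psi\rangle\dd\mu,
\]
where
\[
\mathcal B=\frac{\E|\nabla\tilde\psi|^2-(1-\omega)|\E\nabla\tilde\psi|^2}h+\nu\,\E\frac{p\cdot\zeta}t-(1-\omega)\nu\,\E\Bigl(\frac1t\Bigr)\E(p\cdot\zeta).
\]
On $\mathcal O(x)$ we have $-Ct\le p\cdot\zeta\le0$. Together with \eqref{negligible}, this gives
\[
\mathcal B\ge\frac\omega h\E|\nabla\tilde\psi|^2-C\nu.
\]
Using \eqref{EL} and the Cauchy--Schwarz inequality, we conclude that
\begin{equation}\label{caccioppoli}
\frac1h\int\varphi^2\,\E|\nabla\tilde\psi|^2\dd\mu\le\ell^C\int\bigl(\varphi^2(1+\eps\Lambda)+h|\nabla\varphi|^2\bigr)\dd\mu.
\end{equation}

\emph{Step 4. A lower bound on $A_r$.}
Since $w\le S$,
\[
|\nabla\tilde\psi|^2=w^{-1}[\zeta]\ge\frac{(\zeta\cdot e)^2}{S[e]}.
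\]
Thus \eqref{goal} follows from \eqref{caccioppoli} once we show that
\begin{equation}\label{spread}
\E(\zeta\cdot e)^2\ge\ell^{-C}r^2\qquad\text{on }A_r.
\end{equation}

Fix $X\in A_r$. Since $|p'|^2-|p|^2=O(\eps)$, the midpoint of the segment in \eqref{chord} has $t'\ge r^2/9$, and so $t\ge4t_0$. By \eqref{Zlower}, $Z\ge4$. By \eqref{negligible}, $\int_{\mathcal O(x)}K\dd m\ge Z/2$. Hence there is an integer $0\le j\le\ell^4$ such that the part of $\mathcal O(x)$ where $jh\le\tilde\psi<(j+1)h$ contributes at least $Z/(3\ell^4)$. Consider the convex body
\[
\mathcal C=\{\bar p\in\overline{I(x)}\mid t'\ge0,\ \tilde\psi\le(j+1+C_2)h\}.
\]
Let $t_*=\max_{\mathcal C}t'$ be attained at $p_*$. Since $\dd m=J\dd\bar p$, \eqref{tt} gives
\begin{equation}\label{Zupper}
Z\le C\ell^4e^{-j}(t_*/t_0)^\nu|\mathcal C|\max_{\mathcal C}J.
\end{equation}

The body $\mathcal C$ contains the first half of the segment in \eqref{chord}. Its width $d$ in the direction $e$ is therefore at least $r/3$. Moving $p_*$ by the fraction $1/\nu$ toward one of the two extreme points in this direction, we find $p_1\in\mathcal C$ with
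\[
t'(p_1)\ge(1-1/\nu)t_*,\qquad |(p_1-\tilde p)\cdot e|\ge d/(2\nu).
\]
Let $\mathcal C'=p_1+(4\nu)^{-1}(\mathcal C-p_1)\subset\mathcal C$. On $\mathcal C'$, by concavity of $t'$ and \eqref{tt},
\begin{equation}\label{Cprime}
K\ge C^{-1}e^{-j}(t_*/t_0)^\nu,\qquad |\zeta\cdot e|\ge r/(12\nu).
\end{equation}

It remains to compare $J$ on $\mathcal C'$ and $\mathcal C$. The diameter of $\mathcal C$ is at most $C\eps^{\alpha/2}$, and $J(\tilde p)\ge\eps^n/C$ by \eqref{radial}. On $\mathcal C$, $J$ differs by at most $C\eps^{n+1}$ from its Taylor polynomial $\mathsf P$ of a fixed degree $k\ge2(n+1)/\alpha$. By John's lemma and the equivalence of norms on polynomials of degree $k$,
\[
\max_{\mathcal C}|\mathsf P|\le\frac{C\nu^k}{|\mathcal C'|}\int_{\mathcal C'}|\mathsf P|\dd\bar p.
\]
It follows that $\int_{\mathcal C'}J\dd\bar p\ge\ell^{-C}|\mathcal C|\max_{\mathcal C}J$. With \eqref{Zupper} and \eqref{Cprime}, this proves \eqref{spread}. The dual estimate follows by symmetry.
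\end{proof}

\section{The stay-away estimate}\label{final}

\begin{proposition}\label{apriori}
If $f,g,u,v$ are smooth and $\Gamma\subset\I$, then $\delta\ge C^{-1}$ on $\Gamma$.
\end{proposition}

\begin{proof}
Let $\delta_0\le\min\{r_0,\eps_0\}$ be chosen below, and put
\[
\mathcal W=\frac1\delta+\Lambda+\frac1{\delta^2S[e]}+\frac1{\delta^2S^*[e^*]},\qquad
\mathcal E=\int_{\{\delta<\delta_0\}}\delta^{-k-2}|\nabla\delta|^2\dd\mu.
\]
The energy $\mathcal E$ is finite because $\min_\Gamma\delta>0$. Since $\delta$ is semiconcave, we may test \eqref{inequality} with $(\delta^{-k-1}-\delta_0^{-k-1})_+$. This gives
\[
(k+1)\mathcal E\le C\mathcal E+C\int_{\{\delta<\delta_0\}}\delta^{-k}\mathcal W\dd\mu,
\]
with $C$ independent of $k$. Fix $k\ge n/\alpha$ so large that
\begin{equation}\label{energy}
\mathcal E\le\int_{\{\delta<\delta_0\}}\delta^{-k}\mathcal W\dd\mu.
\end{equation}

For $\eps=2^{-i}\delta_0$ with $i\ge1$, apply Propositions~\ref{poincare} and~\ref{reciprocal} with $\varphi=\min\{1,(2-\delta/\eps)_+\}$. We obtain
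\[
\int_{\{\eps/2<\delta\le\eps\}}\delta^{-k}\mathcal W\dd\mu\le C\eps^{\alpha/2}\int_{\{\eps<\delta<2\eps\}}\delta^{-k-2}|\nabla\delta|^2\dd\mu.
\]
Summing over $i$ and choosing $\delta_0\ge C^{-1}$ small, we get
\[
\int_{\{\delta\le\delta_0/2\}}\delta^{-k}\mathcal W\dd\mu\le C\delta_0^{\alpha/2}\mathcal E\le\tfrac12\mathcal E.
\]
On $\{\delta_0/2<\delta<\delta_0\}$ we have $\delta^{-k}\mathcal W\le C\Lambda$, and $\int\Lambda\dd\mu\le C$. Thus \eqref{energy} gives $\mathcal E\le C$, and consequently
\[
\int\delta^{-k-1}\dd\mu\le C.
\]
Let $\delta_1=\min_\Gamma\delta$. By Lemma~\ref{holder}, $\delta\le2\delta_1$ on a ball of radius $\delta_1^{1/\alpha}/C$ in $M$. Hence $\delta_1^{n/\alpha-k-1}\le C$, and so $\delta_1\ge C^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{stay}]
Suppose first that $f$ and $g$ are smooth. For $0\le\tau\le1$, let $u_\tau$ be the normalized potential for the transport from $f$ to $(1-\tau)f+\tau g$, and let $T_\tau$ be the optimal map. By stability and uniqueness, $u_\tau$ depends continuously on $\tau$ in $C^0(M)$. Let $\mathcal T$ be the set of $\tau$ such that the subdifferential $\partial u_\tau(x)$ is contained in $I(x)$ for every $x$. Clearly $0\in\mathcal T$.

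Let $\tau\in\mathcal T$. By Proposition~\ref{input}(ii), every limit $p$ of gradients of $u_\tau$ at $x$ satisfies $\exp_xp=T_\tau(x)$. Since $p\in I(x)$, it is unique, and so $u_\tau\in C^1$. The contact set is then the graph of the homeomorphism $T_\tau$. Thus $u_\tau$ is strictly $c$-convex, and the same holds for its dual. By Proposition~\ref{input}(iii), both potentials are smooth. Proposition~\ref{apriori} and Lemma~\ref{holder} give
\begin{equation}\label{uniform}
\delta(x,Du_\tau(x))\ge C^{-1},\qquad \|u_\tau\|_{C^{1,\alpha}}\le C,
\end{equation}
uniformly in $\tau\in\mathcal T$. Hence $\mathcal T$ is closed. It is also open, since the subdifferentials of uniformly semiconvex functions converge uniformly to the gradient of a $C^1$ limit. Therefore $1\in\mathcal T$.

For Lipschitz densities, approximate $f$ and $g$ by smooth probability densities with comparable bounds. The estimates \eqref{uniform} and their duals pass to the limit. Finally, the compact set $\{\delta\ge C^{-1}\}\subset\I$ is mapped by $(x,p)\mapsto(x,\exp_xp)$ to a compact set disjoint from the closed set $\{(x,y)\mid y\in\Cut(x)\}$. This proves the theorem.
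\end{proof}

\begin{proof}[Proof of Theorem~\ref{smooth} and Corollary~\ref{iff}]
By Theorem~\ref{stay} and Proposition~\ref{input}(ii), the potentials are $C^1$ and strictly $c$-convex, and the graph of $T$ avoids the cut locus. Proposition~\ref{input}(iii) gives the asserted regularity of $u$ and $v$. It also gives that of $T=\exp Du$ and $T^{-1}=\exp Dv$. This proves Theorem~\ref{smooth} and the sufficiency of \textup{(A3w)} in Corollary~\ref{iff}. The necessity is Loeper's theorem recalled in the introduction.
\end{proof}

\end{document}
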